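# Universality of the Herrero–Velázquez collapse in the fully parabolic Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the fully parabolic Keller–Segel system with relaxation time $\tau>0$ in a smooth bounded planar domain, without any symmetry. Herrero and Velázquez constructed radial solutions which collapse at a finite time $T$. We show that their mechanism is universal. At every blow-up point which absorbs less than twice the critical mass ($8\pi$ in the interior, $4\pi$ on the boundary), the density approaches a single Liouville bubble of width
$$2e^{\tau-1-\gamma/2}\sqrt{T-t}\;e^{-\sqrt{|\log (T-t)|/2}},$$
where $\gamma$ is Euler's constant. All blow-up points are of this kind if and only if the Lyapunov functional stays bounded. In particular, every finite-time blow-up of total mass at most $8\pi$ obeys this law.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain and $\tau>0$. We study
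$$
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla w),\qquad \tau w_t=\Delta w-w+u&\text{in }\Omega\times(0,T),\\
\partial_\nu u=\partial_\nu w=0&\text{on }\partial\Omega\times(0,T),
\end{cases}\tag{KS}
$$
with nonnegative data $u_0\in C(\overline\Omega)$, $u_0\not\equiv0$, and $w_0\in C^1(\overline\Omega)$. Throughout, $(u,w)$ is the classical solution, and its maximal existence time $T$ is finite. Our aim is to determine how it blows up.

The mass of $u$ is conserved, and (KS) has the Lyapunov functional
$$\mathcal E=\int_\Omega (u\log u-uw)+\frac12\|w\|_{H^1}^2,\qquad -\mathcal E'=\mathcal D:=\int_\Omega u|\nabla(\log u-w)|^2+\tau\int_\Omega w_t^2 .$$
The expected blow-up profiles are the *bubbles*
$$U_{\lambda,b}(x)=\frac{8\lambda^2}{(\lambda^2+|x-b|^2)^2},\qquad \int_{\mathbb R^2}U_{\lambda,b}=8\pi .$$

Herrero and Velázquez [HV] constructed radial solutions which concentrate one bubble, and Schweyer [Sc] obtained radially stable examples in the plane. Much less is known about arbitrary solutions. Nagai, Senba and Suzuki [NSS] showed that an isolated blow-up point carries at least the critical mass, and that blow-up points are isolated when $\mathcal E$ is bounded. Mizoguchi [M1] proved that radial blow-up is of type II. Without symmetry, lower bounds on the rate were found by Mizoguchi and Souplet [MS] and by Heihoff and Winkler [HW]. The latter authors describe it as widely open how far the mechanism of [HV] is typical.

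For $\tau=0$, collapse masses are quantized [Su, CLW]. A stable collapse was constructed in [RS, CGMN1], with its exact rate in [CGMN1]; see also [BDPM]. Mizoguchi [M2] proved by comparison that all *radial* blow-up in the plane has this rate; see the survey [BC]. Colliding bubbles have a different rate [CGMN2].

Our starting point is the work of Soga [So] on a system with indirect signal production. It recalls the open problem of whether the collapse mass in (KS) equals or exceeds $8\pi$. It also shows that, for radial grow-up in the indirect system, a bounded Lyapunov functional forces the whole mass to collapse along a sequence of times. We prove that in (KS) the same bound is equivalent to all collapses having the minimal mass, and that it fixes their profile and rate.

**Definition 1.1.** A point $a\in\overline\Omega$ is a *blow-up point* if $u$ is unbounded in every neighbourhood of $(a,T)$. Its *weight* is
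$$m(a)=\lim_{r\to0}\limsup_{t\to T}\int_{\Omega\cap B_r(a)}u(t).$$
Put $m_*(a)=8\pi$ for $a\in\Omega$ and $m_*(a)=4\pi$ for $a\in\partial\Omega$. We call $a$ *simple* if $m(a)=m_*(a)$.

**Main Results.** Let $\gamma$ be Euler's constant and
$$\lambda(t)=2e^{\tau-1-\gamma/2}\,\sqrt{T-t}\;\exp\Big(-\sqrt{\tfrac12|\log(T-t)|}\Big).\tag{1.1}$$

**Theorem 1.2.** *Let $a\in\overline\Omega$ be a blow-up point with $m(a)<2m_*(a)$. Then $a$ is simple. There are $f\in L^1(\Omega)$ and points $x(t)=a+o(\sqrt{T-t})$, lying on $\partial\Omega$ if $a$ does, such that for small $r>0$*
$$\|u(t)-U_{\lambda(t),x(t)}-f\|_{L^1(\Omega\cap B_r(a))}+\lambda(t)^2\|u(t)-U_{\lambda(t),x(t)}\|_{L^\infty(\Omega\cap B_r(a))}\to0\tag{1.2}$$
*as $t\to T$. In particular*
$$\|u(t)\|_{L^\infty(\Omega\cap B_r(a))}\sim 2e^{2+\gamma-2\tau}\,\frac{e^{\sqrt{2|\log(T-t)|}}}{T-t}.$$

**Theorem 1.3.** *The following are equivalent:*

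1. $\inf_{t<T}\mathcal E(t)>-\infty$;
2. *every blow-up point is simple;*
3. *the conclusion of Theorem 1.2 holds at every blow-up point.*

**Corollary 1.4.** *If $\|u_0\|_{L^1}\le8\pi$, there is exactly one blow-up point, it lies on $\partial\Omega$, and (1.2) holds there. If $\|u_0\|_{L^1}\le16\pi$, then (1.2) holds at every interior blow-up point.*

**Remark 1.5.** No closeness of the data to a bubble is assumed. At $\tau=0$, (1.1) is the law of [CGMN1]. Blow-up with mass in $(4\pi,8\pi]$ occurs in every $\Omega$ (Remark 3.8). At points which are not simple, we prove that $m(a)\in m_*(a)\mathbb N$ but do not determine the rate.

**Plan of this paper.** Section 2 contains local estimates, and Subsection 3.1 treats almost stationary states. Subsections 3.2 and 3.3 bound the dissipation and identify the possible weights. Subsections 3.4 and 3.5 show that, at a simple point, the dissipation is essentially no larger than the excess mass and the second moment. This closes a system of moment identities (Subsection 3.6). The theorems are proved in Subsections 3.7 and 3.8.

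## 2. Preliminaries

After shifting the initial time, $u$ and $w$ are smooth and positive on $\overline\Omega\times[0,T)$. Constants may depend on the solution, but not on the time or the scale. We write $\xi=\log u-w$ and $B_r=B_r(0)$. We fix a cut-off $\chi$, the square of a smooth radial function, with $1_{B_1}\le\chi\le1_{B_2}$. Put
$$V_n=-\frac1{2\pi}\log|\cdot|*n,\qquad F(n)=\int n\log n-\frac12\int nV_n .$$
If $n$ has mass $m$, then
$$F\big(r^{-2}n(\cdot/r)\big)=F(n)+\Big(2m-\frac{m^2}{4\pi}\Big)\log\frac1r .\tag{2.1}$$
Thus $F$ takes the same value $F_*$ on all bubbles.

Besides linear parabolic theory [LSU], we use three known results.

- The Trudinger–Moser inequality: $\log\int e^v\le C(1+\|v\|_{H^1}^2)$ on smooth bounded domains.
- The logarithmic Hardy–Littlewood–Sobolev inequality [CaL]: for bounded, compactly supported $n\ge0$ of mass $m$,
$$\iint n(x)n(y)\log\frac1{|x-y|}\le\frac m2\int n\log n+\frac{m^2}2\Big(1+\log\frac\pi m\Big).\tag{2.2}$$
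- The theorem of Chen and Li [ChL]: if $-\Delta v=e^v\in L^1(\mathbb R^2)$, then $e^v$ is a bubble.

**Charts and scales.** Near $a\in\overline\Omega$ we use a conformal coordinate $x$ which sends $a$ to $0$ and is isometric at $a$. For $a\in\Omega$ it is a translation. For $a\in\partial\Omega$ it maps onto a half-disc, and we reflect $u$ and $w$ evenly, which doubles the weight. In both cases, in some disc $B_{4r_0}$,
$$\rho u_t=\nabla\cdot(u\nabla\xi),\qquad -\Delta w=\rho u-g,\qquad g=\rho(\tau w_t+w),$$
where $\rho>0$ is Lipschitz and $\rho(0)=1$. For Lipschitz $\varphi$ with compact support,
$$\Big|\frac d{dt}\int\rho u\varphi\Big|\le\int u|\nabla\xi||\nabla\varphi|.\tag{2.3}$$

The solution *at scale $R$* is $(R^2u,w)(Ry,T+R^2t)$, denoted by the same letters. Other centres are allowed. It satisfies the same equations with $\rho(Ry)$ and $g=\rho(\tau w_t+R^2w)$. The space-time integral of the dissipation is invariant. At any scale we put
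$$\mathfrak d=\int\chi^2\big(u|\nabla\xi|^2+\tau\rho w_t^2\big)\,dy.$$

**Lemma 2.1.** *For $k\ge1$, $r>0$ and $t<T$,*
$$\|w(t)\|_{L^k(\Omega)}\le Ck,\qquad \|\nabla w(t)\|_{L^{3/2}(\Omega\cap B_r(x))}\le Cr^{1/3}.$$
*Hence $\int_\Omega e^{cw}\le C$ for some $c>0$.*

*Proof.* Use Duhamel's formula with
$$\|e^{h\Delta}u\|_k\le Ch^{-1+1/k},\qquad \|\nabla e^{h\Delta}u\|_k\le Ch^{-3/2+1/k}.$$
For the gradient, take $k=3/2$ when $h<r^2$ and $k=\infty$ otherwise. ∎

The gradient bound is scale invariant.

**Lemma 2.2.** *There is $\varepsilon_0\in(0,1)$ such that, if $\int_{B_r(x_0)}\rho u(t)\le\varepsilon_0$ for $t\in[t_0-r^2,t_0]$, then $r^2u+r|\nabla w|\le C$ in $B_{r/2}(x_0)\times[t_0-r^2/4,t_0]$.*

*Proof.* Let $Q_r=B_r\times[-r^2,0]$. Suppose first that, after some rescaling and translation, $u\le4$ in $Q_1$. By Lemma 2.1, $w$ differs from a weighted spatial mean by a bounded amount in $L^1(B_1)$. By the equation, this mean is Lipschitz in time. The source $\rho(u-R^2w)$ is bounded in $L^5$, so $|\nabla w|\le C$ in $Q_{3/4}$. Then $u$ is uniformly Hölder continuous in $Q_{1/2}$. In particular, $u(0,0)=1$ implies $\int_{B_1}\rho u(0)\ge c$.

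Take $\varepsilon_0<c$. In the given cylinder, maximize $d^2u$, where $d$ is the parabolic distance to the parabolic boundary. If the maximum exceeded $4$, rescaling by $u^{-1/2}$ at the maximum point would give $u(0,0)=1$ and $u\le4$ in $Q_1$, a contradiction. So $d^2u\le4$, and the first step bounds $\nabla w$. ∎

In such cylinders we freely apply the local maximum principle and the Harnack, Hölder and Schauder estimates.

The next lemma says that a concentrated mass is hard to move. It uses $\tau>0$.

**Lemma 2.3.** *For $\theta\in(0,10^{-2})$ there is $r_\theta>0$ with the following property. At any small scale $R$, if $10^{-3}\le t_2-t_1\le1$, then $\mathbf c(t)=\int\chi^2\rho u\,y\,dy$ satisfies*
$$|\mathbf c(t_2)-\mathbf c(t_1)|\le C\theta\Big(R^2+\int_{t_1}^{t_2}\mathfrak d\Big)^{1/2}+C\sup_{[t_1,t_2]}\int_{r_\theta<|y|<2}\rho u .$$

*Proof.* A logarithmic cut-off gives $\Psi\in C_c^\infty(B_1;\mathbb R^2)$ with $|\Psi|\le|y|$, $\|\Psi\|_{H^2}\le\theta^2$, and $\Psi=y$ on some $B_{r_\theta}$. Up to the last term in the claim, $\mathbf c$ equals
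$$\int\rho u\Psi=-\int w\Delta\Psi+\int g\Psi .$$
The first term on the right has time derivative $O(\theta^2\sqrt{\mathfrak d})$. The second is $O(\theta^2(R+\sqrt{\mathfrak d}))$. Also $|\mathbf c'|\le C\sqrt{\mathfrak d}$ by (2.3). Now compare $\mathbf c(t_1)$ and $\mathbf c(t_2)$ with their averages over the adjacent subintervals of length $\theta^2$. ∎

## 3. Concentration around blow-up points

### 3.1. Fundamental inequalities and lemmas

For $n>0$ and $w$ put $\mathsf e=n|\nabla(\log n-w)|^2+|\Delta w+n|^2$. We call a sequence $(n_k,w_k)$ *admissible* in an open set $O$ if
$$\int_O(n_k+\mathsf e_k)\le C,\qquad \int_{B_r(x)}|\nabla w_k|\le Cr\quad\text{for all }B_r(x)\subset O.$$
By Lemma 2.1, $(\rho u,w)$ is admissible along any sequence of times and scales at which the rescaled dissipation in $O$ is bounded.

For a cut-off $\varphi$, expanding the square and integrating by parts gives
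$$4\int\varphi^2|\nabla\sqrt n|^2\le\int\varphi^2(\mathsf e+3n^2)+4\int n|\nabla\varphi|^2 .$$
Combine this with $\|\varphi n\|_2\le C\|\nabla(\varphi n)\|_1$. We obtain $\varepsilon_1>0$ such that
$$\int_{B_r(x)}n\le\varepsilon_1\ \Longrightarrow\ \int_{B_{r/2}(x)}\big(n^2+|\nabla\sqrt n|^2\big)\le C\int_{B_r(x)}\Big(\mathsf e+\frac n{r^2}\Big).\tag{3.1}$$

The first lemma is in the spirit of Li and Shafrir [LS].

**Lemma 3.1.** *Let $(n_k,w_k)$ be admissible near $0$, and let $n_k$ converge weakly to a measure with an atom $m>0$ at $0$. Then $m=8\pi N$ with $N\in\mathbb N$. Along a subsequence there are $x^j\to0$ and $\lambda^j\to0$, with $|x^i-x^j|/\lambda^j\to\infty$ for $i\ne j$, such that*
$$\lim_{r\to0}\limsup_{k\to\infty}\Big\|n_k-\sum_{j=1}^NU_{\lambda^j,x^j}\Big\|_{L^1(B_r)}=0 .$$

*Proof.* Choose $r_*$ so that the limit measure of $\overline B_{4r_*}\setminus\{0\}$ is less than $\varepsilon_1$. For $x\in\overline B_{r_*}$, let $r_k(x)$ be the largest $r\le r_*$ with $\int_{B_r(x)}n_k\le\varepsilon_1$. Given $x^1,\dots,x^j$, let $d_k(x)=\min_i|x-x^i|$, with $d_k=1$ if $j=0$.

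Suppose that $\max d_k/r_k\to\infty$ along a subsequence. For $j=0$ this holds by (3.1). A maximum point $x^*$ tends to $0$, and $r_k\ge r_k(x^*)/2$ within distance $d_k(x^*)/2$ of it. Rescale about $x^*$ by $r_k(x^*)$. By (3.1), $\sqrt{n_k}$ is bounded in $H^1_{loc}$ and $w_k-c_k$ in $H^2_{loc}$, for suitable constants $c_k$. The limit satisfies $-\Delta w=n=ce^w$ and has finite positive mass, so it is a bubble.

This defines $x^{j+1}$ and $\lambda^{j+1}$. The new bubble is separated from the old ones, because $d_k(x^*)/r_k(x^*)\to\infty$ and $r_k\ge c\lambda^i$ within distance $O(\lambda^i)$ of $x^i$. Each step uses mass $8\pi$. So the process stops after $N$ steps, and then $r_k\ge cd_k$.

It remains to exclude mass in the necks. Let $\bar w(r)$ be the mean of $w_k$ on $\partial B_r(x^j)$. For large $K$, small $r_1$ and $K\lambda^j\le r\le r_1$,
$$-2\pi r\bar w'\ge7\pi-Cr\ge6\pi .$$
Consider the convex cell $\{|x-x^j|=d_k(x)\}$. There, (3.1) bounds the oscillation of $w_k$ on $B_{cd_k(x)/4}(x)$. With the gradient bound and the Poincaré and trace inequalities, this gives $|w_k(x)-\bar w(|x-x^j|)|\le C$.

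Put $z=\sqrt{n_k}e^{-w_k/2}$, so that $4e^{w_k}|\nabla z|^2\le\mathsf e_k$. Along rays from $x^j$,
$$\partial_r(r^2e^{\bar w}z^2)\le-\tfrac12re^{\bar w}z^2+2r^3e^{\bar w}z_r^2 .$$
Integrate within the cell, and average the starting radius over $[K\lambda^j,2K\lambda^j]$. The mass in the part $2K\lambda^j<r<r_1$ of the cell is then at most $CK^{-2}+Cr_1^2+o(1)$. ∎

From now on $\eta\in(0,1/10]$ is arbitrary, $p=2/(2-\eta)$, and constants may depend on $\eta$.

**Lemma 3.2.** *There is $\varepsilon_2>0$ with the following property. Let $n\ge0$ be Lipschitz and supported in $\overline B_2$, with*
$$\nabla n-n\nabla V_n=\sqrt n\,h_1+nh_2,\qquad \|h_1\|_2+\|h_2\|_{L^{2/\eta}(B_2)}\le\delta .\tag{3.2}$$
*Let $I_0=\min_b\int n|x-b|^2$ and $\kappa=\delta I_0^{1/2-\eta}$. Suppose that $\kappa\le\varepsilon_2$ and that $n$ is within $L^1$-distance $\varepsilon_2$ of a bubble. Then some $U=U_{\lambda,b}$ satisfies*
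$$\|n-U\|_1+\|n-U\|_p\le C\kappa,\qquad\int n\sigma^2\le CI_0,\qquad\text{where }\sigma^2=\lambda^2+|x-b|^2 .$$

*Proof.* By the implicit function theorem, choose $U$ so that $v=n-U$ is orthogonal to $\partial_\lambda U$ and $\partial_bU$, and $\|v\|_1\le C\varepsilon_2$. This closeness forces $\lambda\le1$, $|b|\le3$ and $\int n\sigma^2\le CI_0$. Put
$$\|v\|_*=\|\sigma^{1-\eta}\nabla v\|_1+\|\sigma^{-\eta}v\|_1,\qquad \mathcal Lv=\nabla v-v\nabla V_U-U\nabla V_v .$$

We claim that $\|v\|_*\le C\|\sigma^{1-\eta}\mathcal Lv\|_1$ under the orthogonality conditions. By scaling, let $\lambda=1$ and $b=0$. Then
$$\int \operatorname{sgn}(v)\,\sigma^{-\eta}x\cdot(\nabla v-v\nabla V_U)\ge\int|v|\sigma^{-\eta}(2-4\sigma^{-2}),$$
and $\|\sigma^{1-\eta}U\nabla V_v\|_1\le C\|v/\sigma\|_1$. So the claim holds up to the compact term $C\|v/\sigma\|_1$, and it suffices to identify the kernel.

If $\mathcal Lv=0$, then $\psi=v/U$ satisfies $\nabla\psi=\nabla V_v$. Hence $-\Delta\psi=U\psi$, and the mean of $|\nabla\psi|$ on $B_R$ tends to $0$. The $k$-th Fourier coefficient of $\psi$ is a multiple of $r^k\big(k+\frac{1-r^2}{1+r^2}\big)$, so it vanishes for $k\ge2$. Thus $v\in\operatorname{span}(\partial_\lambda U,\partial_bU)$, which proves the claim.

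Now $\mathcal Lv=\sqrt nh_1+nh_2+v\nabla V_v$. Sobolev's inequality gives $\|\sigma^{1-\eta}v\|_2\le C\|v\|_*$. Treating $|x-y|\ge\sigma(x)/2$ and its complement separately, the Hardy–Littlewood–Sobolev inequality gives
$$\|\sigma^{1-\eta}v\nabla V_v\|_1\le C\|v\|_1\|v\|_*+C\|\sigma^{(1-\eta)/2}v\|_{4/3}^2\le C\|v\|_1\|v\|_* .$$
Furthermore $\|\sigma^{1-\eta}\sqrt nh_1\|_1\le C\kappa$ and $\|\sigma^{1-\eta}nh_2\|_1\le\delta\|\sigma^{1-\eta}n\|_p$, where
$$\|\sigma^{1-\eta}n\|_p\le C\lambda^{1-2\eta}+\|\sigma^{1-\eta}v\|_1^{1-\eta}\|\sigma^{1-\eta}v\|_2^\eta\le CI_0^{1/2-\eta}(1+\|v\|_*).$$
Hence $\|v\|_*\le C\kappa$, and $\|v\|_p\le C\|v\|_*$ by interpolation. Since $v=-U$ outside $B_2$, we have $\lambda^2\le C\|v\|_p$, and so $\|v\|_1\le C\|v\|_p$. ∎

Let $n\ge0$ be supported in $\overline B_2$, and let $U$ be $0$ or a bubble with $\lambda\le1$ and $|b|\le3$. Then
$$|F(n)-F(U)|\le C\big(\|n-U\|_p^{1-\eta}+\|n-U\|_p^2\big).\tag{3.3}$$
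Indeed, with $v=n-U$,
$$|n\log n-U\log U|\le C|v|\,(1+|\log|v||+\log_+U).$$
Both $\log_+U$ and $V_U$ are bounded in $L^{2/\eta}(B_4)$. The tails outside $B_4$ are $O(\lambda^2\log(2/\lambda))$, and $\lambda^2\le C\|v\|_p$.

**Lemma 3.3.** *In the setting of Lemma 3.1, the following hold along a subsequence.*

(a) *If $m=8\pi$, then $\|n_k-U_k\|_{L^p(B_r)}\le C$ for some $r>0$ and some bubbles $U_k\rightharpoonup8\pi\delta_0$.*

(b) *If the sequence is admissible in $B_3$, and $n_k\rightharpoonup m\delta_0$ there with $m>8\pi$, then $F(\chi^2n_k)\to-\infty$.*

*Proof.* (a) Rescale by a small $r$ and put $n=\chi^2n_k$. Then (3.2) holds with $h_2=\nabla(w_k-V_n)$. By (3.1), $\Delta(w_k-V_n)$ is bounded in $L^2(B_3)$, so $\delta\le C$ independently of $r$. By Lemma 3.1, both $I_0$ and the distance to a bubble are small for small $r$ and large $k$. Apply Lemma 3.2.

(b) Let $d_j=\min_{i\ne j}|x^i-x^j|$ and $d=\min_j d_j$. Let $n^j$ be the restriction of $n_k$ to $B_{d_j/4}(x^j)$. Apply (a) at scale $d_j$, together with (3.1), (3.3) and (2.1). This gives $F(n^j)=o(|\log d|)$.

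The rest of $\chi^2n_k$ has mass $o(1)$ and, by (3.1), $L^2$-norm at most $C/d$. By Jensen's inequality its entropy is at most $o(|\log d|)$. The interaction of the closest pair contributes $-(32\pi+o(1))|\log d|$ to $F$. All remaining terms are bounded above. ∎

### 3.2. Logarithmic bound for the dissipation

For radial functions, Mao, Liu and Li [MLL], refining work of Mizoguchi and Winkler, proved that $-\mathcal E\le C\log(2+\mathcal D)$. Without symmetry we use in addition that $u$ cannot be too small. Put
$$\Gamma=\frac{\|1/u\|_{H^1}^2}{\|1/u\|_2^2},\qquad Q=2+\mathcal D+\Gamma .$$
The next two lemmas take place in $\Omega$, where $g=\tau w_t+w$ and $\|g\|_2^2\le C(1+\mathcal D)$.

**Lemma 3.4.** *For some $c>0$,*
$$\int_\Omega u^{-c}\le C,\qquad \|1/u\|_{H^1}\le Q^C,\qquad \int_0^t\Gamma\le C+C\int_0^t\mathcal D .$$

*Proof.* Let $q=e^{t/\tau}$ and $W=u^{-\alpha}e^{-qw}$, a weighted functional of the type used in [W]. Since $(qw)_t\ge\frac q\tau\Delta w$, integration by parts gives
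$$\frac d{dt}\int W\le-\int W\Big[\alpha(1+\alpha)|\nabla\log u|^2-\alpha\Big(1+\alpha-q-\frac q\tau\Big)\nabla\log u\cdot\nabla w+q\Big(\frac q\tau-\alpha\Big)|\nabla w|^2\Big].$$
The quadratic form is nonnegative for small $\alpha>0$. Hölder's inequality and Lemma 2.1 give the first bound.

Put $z=1/u$. Interpolating between $L^c$ and $L^4$ gives $\|z\|_2\le C\|z\|_{H^1}^{1-\vartheta}$ for some $\vartheta>0$. This yields the second bound. Finally,
$$\frac d{dt}\|z\|_2^2=-6\|\nabla z\|_2^2+3\int z^2(g-u)\le-6\|\nabla z\|_2^2+C\|g\|_2\|z\|_2\|z\|_{H^1}.$$
Hence $(\log\|z\|_2^2)'\le-\Gamma+C(1+\mathcal D)$. Mass conservation bounds $\|z\|_2$ from below, and the third bound follows. ∎

**Lemma 3.5.** *We have $S:=\int_\Omega u\log_+u\le Q^C$.*

*Proof.* Let $H=1+\|\nabla w\|_2^2$. From $\mathcal E\le\mathcal E(0)$ and $\int uw=\|\nabla w\|_2^2+\int gw$ we get
$$S\le \tfrac12H+C\sqrt Q .$$
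Test $-\Delta w=u-g$ with $\log_+u$, and use $\int_{u>1}|\nabla\xi|^2\le Q$. This gives $\int_{u>1}|\nabla w|^2\le S+C\sqrt{HQ}$, and therefore
$$H\le4\int_{u\le1}|\nabla w|^2+CQ .$$

Let $\epsilon=H^{-3/4}$. By the Trudinger–Moser inequality, choose $L=CH$ with $\int e^{10(w-L)}\le1$. We estimate three regions. Testing with $(w-L)_+$ and using $ab\le a\log_+a+e^b$,
$$\int_{w>L}|\nabla w|^2\le \frac S{10}+C\sqrt Q\le\frac H{20}+C\sqrt Q .$$
Since $\nabla w=\nabla\log u-\nabla\xi$,
$$\int_{\epsilon<u\le1}|\nabla w|^2\le2\|\nabla(1/u)\|_2^2+\frac{2Q}\epsilon .$$
Testing with $\min(1,\epsilon/u)^2\min(w,L)$,
$$\int_{u\le\epsilon,\ w\le L}|\nabla w|^2\le C\sqrt Q+2L\epsilon\sqrt H\,\|\nabla(1/u)\|_2 .$$
With Lemma 3.4 these give $H\le H^{3/4}Q^C$, which proves the claim. ∎

**Lemma 3.6.** *We have $-\mathcal E\le C\log Q$.*

*Proof.* **(Step 1)** In a chart, put $n=\rho u1_{B_{4r_0}}$ and $\phi=w-V_n$. Then $\|\phi\|_{H^2(B_{2r_0})}\le C\sqrt Q$, and
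$$\nabla n-n\nabla V_n=n\nabla(\xi+\log\rho+\phi).$$
By Lemma 3.5 and the Trudinger–Moser inequality, this has norm at most $\Lambda=Q^C$ in $L^1(B_{2r_0})$.

Let $B_r(b)\subset B_{r_0}$ and $d=|x-b|$. Let $m(r)$ be the mass in $B_r(b)$, and put $X(x)=(x-b)\min(1,r/d)$. The kernel
$$k(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}$$
is nonnegative and equals $1$ on $B_r(b)^2$. It is at least $r/(2d)$ if $d>r$ and $|y-b|\le r/10$. Test with $\chi(x/r_0)X$, and note that the derivatives of the cut-off cost $O(r)$:
$$\frac{m(r)^2}{4\pi}+\frac{m(r/10)}{4\pi}\int_{d>r}\frac{r\,n}d\le2m(r)+\int_{d>r}\frac{r\,n}d+C\Lambda r .$$
So either $m(r/10)\le4\pi$ or $m(r)\le8\pi+C\Lambda r$. Hence every small disc of radius $r$ meeting $B_{r_0/2}$ has mass at most $8\pi+C\Lambda r$.

**(Step 2)** Let $\Sigma$ be the double of $\Omega$. The Green function $G$ of $1-\Delta$ on $\Sigma$ equals $-\frac1{2\pi}\log|x-y|+O(1)$ in each chart. Minimizing in $w$ gives
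$$2\mathcal E\ge\int_\Sigma u\log u-\frac12\iint Guu .$$
Take a Lipschitz partition of unity $\{\chi_i\}$ subordinate to finitely many discs $B_{r_0/2}$. Since $\sum_i\min(\chi_i(x),\chi_i(y))\ge1-C\operatorname{dist}(x,y)$,
$$G(x,y)\le\frac1{2\pi}\sum_i\min(\chi_i(x),\chi_i(y))\log_+\frac r{|x-y|_i}+C\log\frac1r ,$$
where $|\cdot|_i$ refers to the $i$-th chart.

Apply (2.2) to $\rho u1_{\{\chi_i>\theta\}}1_{B_r(b)}$. Integrate over $\theta\in(0,1)$ and with respect to $db/(\pi r^2)$, and sum over $i$. Since $|B_r(x)\cap B_r(y)|\ge\pi r^2(1-|x-y|/r)$, Step 1 yields
$$\frac12\iint Guu\le(1+C\Lambda r)\int_\Sigma u\log_+u+C\log\frac1r .$$
Choose $r=Q^{-C}$ so that $\Lambda rS\le1$. ∎

**Proposition 3.7.** *We have $\int_0^t\mathcal D\le C(1+|\log(T-t)|)$. In particular $\int_0^T\sqrt{\mathcal D}<\infty$.*

*Proof.* By Lemmas 3.4 and 3.6, $y(t)=\int_0^tQ$ satisfies
$$y\le C+C(\mathcal E(0)-\mathcal E)\le C\log y' .\tag{3.4}$$
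Integrate $y'e^{-y/C}\ge1$ over $(t,T)$. The last claim follows by summing over dyadic intervals. ∎

**Remark 3.8.** For $t<1$, the constants in Lemmas 3.4–3.6 depend only on $\Omega$, $\tau$ and upper bounds for $\|u_0\|_1$, $\|1/u_0\|_\infty$, $\sup_k\|w_0\|_k/k$ and $\mathcal E(0)$. Keeping the term $\mathcal E(0)$ in (3.4), we see that blow-up occurs before time $1$ once $\mathcal E(0)$ is sufficiently negative. For $a\in\partial\Omega$, $c>0$ and $\alpha>1$, the data
$$u_0=c+\alpha U_{\lambda,a},\qquad w_0=C-2\alpha\log(\lambda^2+|x-a|^2)$$
obey these bounds as $\lambda\to0$, and $\mathcal E(0)\sim-8\pi\alpha(\alpha-1)\log(1/\lambda)$. So finite-time blow-up occurs at every mass above $4\pi$.

### 3.3. The weights

By Proposition 3.7 and (2.3), $u(t)$ converges weakly to a measure as $t\to T$. By Lemma 2.2, every blow-up point is an atom of mass at least $c>0$. Elsewhere the convergence is locally uniform. Thus there are finitely many blow-up points, and
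$$u(t)\rightharpoonup\sum_am(a)\delta_a+f,\qquad f\in L^1(\Omega).\tag{3.5}$$
By Lemma 3.4, $f>0$ almost everywhere.

Fix a blow-up point $a$, and let $m=8\pi m(a)/m_*(a)$ be its weight in the chart.

**Lemma 3.9.** *Suppose that, at scales $R_k\to0$ and for some $K>0$,*
$$\int_{-1}^0|t|^{1/2}\int_{B_K}\big(u|\nabla\xi|^2+w_t^2\big)\le C,\qquad \sup_{-1\le t<0}\int_{B_K\setminus B_{K/2}}\rho u\le\frac{\varepsilon_0}2 .\tag{3.6}$$
*Then $m\in8\pi\mathbb N$. If $m=8\pi$, then $\rho u(t)\rightharpoonup8\pi\delta_0$ in $B_K$, uniformly for $t\in[-1,0)$.*

*Proof.* By (2.3), a subsequence converges, uniformly in $t$, to a weakly continuous family of measures $\mathfrak m_t$ with $\mathfrak m_0=m\delta_0$. The set $\mathcal S=\{(y,t):\mathfrak m_t(\{y\})\ge\varepsilon_0\}$ is closed and has finite time slices.

Outside $\mathcal S$, for $-1<t\le0$, Lemma 2.2 shows that $\mathfrak m_t$ has a continuous density. This density solves a linear parabolic equation with locally bounded drift, and it vanishes at $t=0$. By Harnack's inequality it vanishes for $K/2<|y|<K$. A disc minus a finite set is connected, so it vanishes everywhere outside $\mathcal S$.

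Thus $\mathfrak m_t$ is a finite sum of atoms, of total mass $m$ by (2.3). By Fatou's lemma, Lemma 3.1 applies at almost every time. Hence $m\in8\pi\mathbb N$.

If $m=8\pi$, it follows that $\mathfrak m_t=8\pi\delta_{q(t)}$, where $q$ is absolutely continuous and $q(0)=0$. For almost every $t_0$, the limiting dissipation in $[t_0,t_0+h]$ is $O(h)$, and then $q$ moves by $O(h)$. Apply Lemma 2.3 about $(q(t_0),t_0)$ at scale $\sqrt hR_k$. It gives $|q(t_0+h)-q(t_0)|\le C\theta h$ for small $h$. Since $\theta$ is arbitrary, $q\equiv0$. ∎

**Proposition 3.10.** *There are scales $R_k\to0$ satisfying (3.6). Consequently $m(a)\in m_*(a)\mathbb N$ at every blow-up point.*

*Proof.* Let $s=-\log(T-t)$ and $d(s)=(T-t)\mathcal D(t)$. Then $\int^sd\le Cs$ for large $s$. So $\int_s^\infty e^{(s-s')/2}d(s')\,ds'$ has bounded averages, and it is bounded along some $s_k\to\infty$. With $R_k=e^{-s_k/2}$ this is the first bound, uniformly in $K$. By (2.3) and (3.5), the mass in the annulus is at most $C/K+o(1)$. Take $K$ large. ∎

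### 3.4. Localized Lyapunov functional

Work at a scale $R$, and assume that
$$u+|\nabla w|\le C\qquad\text{for }1/4\le|y|\le4 .\tag{3.7}$$
Put $n=\chi^2\rho u$, $\phi=w-V_n$ and $A=\{1/2\le|y|\le3\}$. Define
$$\mathcal F=F(n)+\frac12\int\chi^2|\nabla\phi|^2,\qquad \omega=R^2+\sup_A\big(|\nabla\phi|^2+u(1+\log^2u)\big),\qquad\delta_R^2=\mathfrak d+\omega .$$
Note that $\omega\le C$, and that $\Delta\phi=g$ in $B_1$. Elliptic estimates give
$$\|\nabla\phi\|_{H^1(B_{3/4})}+\|\nabla\phi\|_{L^{2/\eta}(B_2)}+\operatorname{osc}_{B_2}\phi\le C\delta_R .\tag{3.8}$$
So (3.2) holds with $\delta=C\delta_R$ and
$$h_1=\sqrt n\,\nabla(\xi+\log\rho)+2\sqrt{\rho u}\,\nabla\chi,\qquad h_2=\nabla\phi .$$

**Lemma 3.11.** *Under (3.7), $|\mathcal F'+\mathfrak d|\le C\sqrt{\mathfrak d\,\omega}$. If also $\int n\le9\pi$, then $|F(n)|+|\mathcal F|\le C(1+\delta_R)^{1/2}$.*

*Proof.* Let $\tilde\phi$ be $\phi$ minus its mean on $A$, and put $\Pi=\chi^2\tilde\phi+V_{\nabla\cdot(\tilde\phi\nabla\chi^2)}$. Then
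$$\int\chi^2\nabla\phi\cdot\nabla V_{n_t}=\int n_t\Pi,\qquad \|\Pi-\tilde\phi\|_{C^1(B_2)}\le C\sqrt\omega .$$
With $\Xi=\log n+1-V_n-\Pi$ we obtain
$$\mathcal F'=-\int u\nabla\xi\cdot\nabla(\chi^2\Xi)-\int w_t\,\nabla\cdot(\chi^2\nabla\phi).$$
Here $\nabla\Xi=\nabla\xi+2\nabla\chi/\chi+O(\sqrt\omega)$ and $\Delta\phi=g-(1-\chi^2)\rho u$. Since $\chi$ is a square, $|\Xi\nabla\chi|\le C(1+|\log u|)1_A$. The Cauchy–Schwarz inequality gives the first claim.

By Lemma 2.1, $\nabla\phi$ is bounded in $L^{3/2}(B_2)$. The Gagliardo–Nirenberg inequality and (3.8) give $\int\chi^2|\nabla\phi|^2\le C(1+\delta_R)^{1/2}$. By (3.3), it remains to find $U$, a bubble or $0$, with
$$\|n-U\|_p\le C(1+\delta_R)^\eta .$$
Suppose this fails along a sequence, and dilate by $10(1+\delta_R)$. The sequence is then admissible in the image of $B_1$. If there is no concentration, summing (3.1) bounds $\|n\|_2$, and we take $U=0$. Otherwise, Lemma 3.1 and $\int n\le9\pi$ allow only one concentration point, of mass $8\pi$. Lemma 3.3(a) near that point and (3.1) elsewhere give $\|n-U\|_p\le C$. Undoing the dilation yields a contradiction. ∎

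Until the end of Subsection 3.7, the point $a$ is simple. We write $\ell=\sqrt{T-t}$.

**Lemma 3.12.** *For every $\theta>0$, $M(t):=\int_{|x|<\theta\ell}\rho u\to8\pi$ as $t\to T$.*

*Proof.* We may take $\theta<\varepsilon_0/32$, and it suffices to show $\liminf M\ge8\pi-\theta$. By Lemma 3.9 and Proposition 3.10, $M>8\pi-\theta$ on arbitrarily long intervals of $\log(T-t)$. If the claim fails, let $t_k$ be the first times after such intervals with $M(t_k)=8\pi-\theta$.

Fix a large $K$ and work at scale $K\ell(t_k)$. For large $k$, the mass in $B_5$ is at most $8\pi+\theta$ for $t\ge-4$. The mass in $B_{1/16}$ is at least $8\pi-\theta$ for $-4\le t\le-K^{-2}$. Let $t_*\le0$ be maximal such that
$$\int\rho u\,\chi(16y)\ge8\pi-2\theta\qquad\text{on }[-4,t_*).$$
By Lemma 2.2, (3.7) holds on $[-3,t_*)$, uniformly in $k$ and $K$.

By Lemma 3.11, $\mathcal G=\mathcal F-Ct$ satisfies $\mathcal G'\le-\frac12(1+\mathfrak d)\le-c\,\mathcal G^4$. Hence $\mathcal G(-2)\le C$ and $\mathcal G(t)\ge-C(t_*-t)^{-1/3}$. It follows that
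$$\int_{-2}^t\mathfrak d\le C(t_*-t)^{-1/3},\qquad\int_{-K^{-2}}^{t_*}\sqrt{\mathfrak d}\le CK^{-2/3}.$$
For large $K$, (2.3) forces $t_*=0$. Then (3.6) holds in $B_1$, and Lemma 3.9 gives $M(t_k)\to8\pi$, a contradiction. ∎

### 3.5. Estimates at a simple point

Let $s=-\log(T-t)$ and $y=x/\ell$. Unless stated otherwise, $u,w,n,\phi,\mathfrak d,\omega$ now refer to the scale $\ell$ at the time $t$. By Lemmas 3.12 and 2.2, there is $r_1>0$ such that, for each $\theta>0$ and large $s$,
$$|y|^2u+|y||\nabla w|\le C\qquad\text{for }\theta\le|y|\le2r_1/\ell .\tag{3.9}$$
Integrals of $u$ over the plane contain the fixed cut-off $\chi(x/r_1)$. Against exponentially decaying weights, the region $|x|\ge c$ contributes $O(e^{-10s})$, which we neglect. Define
$$b=\frac1{8\pi}\int ny,\qquad z=y-b,\qquad\zeta=\frac{|z|^2}4,\qquad\mu=\frac1{4\pi^2}\int n|z|,$$
$$I=\int\rho u\,\zeta e^{-\zeta},\qquad E=\int\rho u\,(1+\zeta)e^{-\zeta}-8\pi .$$
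If $n$ were a bubble, $b$ and $\mu$ would be its centre and width. By Lemma 3.12, $b,\mu,I,E\to0$.

For a bounded function $h>0$ on $[s_0,\infty)$, with $s_0$ large, define its envelope
$$h^*(s)=\sup_{s'\ge s_0}\varpi(s-s')h(s'),\qquad\varpi(r)=\min(e^{-\beta r},e^{r/2}),\qquad\beta=0.99 .$$
Put $X=(|E|+I)^*$ and $Z=(|E|+I+|b|^2)^*$. Both tend to $0$, and $X(s')\le X(s)/\varpi(s-s')$, and likewise for $Z$. Moreover
$$\ell^2\le CX^{1/\beta},\qquad \mu^2+\int n|z|^2+\Big|\int n-8\pi\Big|\le CX .$$

We write $A\lessapprox B$ if $|A|\le C_\eta X^{-C\eta}B$ for all small $\eta$ and large $s$, with an absolute constant in the exponent.

**Lemma 3.13.** *There is $r_2>0$ such that*
$$u\le CX,\qquad\Big|\nabla w+\frac{4y}{|y|^2}\Big|\le C\sqrt Z\qquad\text{for }\tfrac12\le|y|\le r_2/\ell .\tag{3.10}$$
*Also $\nabla w\to-4y/|y|^2$ locally uniformly in $y\ne0$. With $\delta^2=\mathfrak d+\omega+Z$,*
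$$Z+\int_s^{s+1}\delta^2\lessapprox X .\tag{3.11}$$

*Proof.* **(Step 1)** Let $\varphi=(1-\chi)(|y|^{-2}+|y|^{-3})$ and $P=\int\rho u\varphi$. For $|y|\ge2$ we have $\frac y2\cdot\nabla\varphi=-\varphi-\frac12|y|^{-3}$. By (3.9), $\Delta\varphi+\nabla w\cdot\nabla\varphi=O(|y|^{-4})$. Hence
$$P'\le-P+CI+Ce^{-s},\tag{3.12}$$
and so $P\le CX$.

The function $e^sX$ is nondecreasing. Therefore, for $|y|=r\ge1/4$ with $r\ell$ small, the mass in $B_{r/4}(y)$ is at most $CXr^2$ throughout the corresponding backward cylinder. The local maximum principle gives $u\le CX$ for these $y$.

**(Step 2)** Return to the original variables. Let $G$ be the Neumann Green function of $1-\Delta$. In the chart, $m(a)G(\cdot,a)+4\log|x|$ is $C^1$. The function $\tilde w=w-m(a)G(\cdot,a)$ solves the signal equation with source $u-m(a)\delta_a$.

At a time $t'$, split this source at $|x|=\ell'/4$ and at a small fixed radius $2r_2$.

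- The inner part, applied to a function $\psi$, is at most $C\sqrt{Z(s')}\sup_{|x|\le\ell'/4}(|\psi|+\ell'|\nabla\psi|)$.
- The middle part is bounded by $CX(s')/\ell'^2$.
- The outer part and the initial value contribute $O(1)$ to $\nabla\tilde w$ in $B_{r_2}$.

If $|x|\ge\ell/2$ and $|x'|\le\ell'/4$, then $|x-x'|+\sqrt{t-t'}\ge c\ell'$. The Gaussian bounds for the Neumann heat kernel and its derivatives therefore give
$$|\nabla\tilde w(x,t)|\le C+C\int^t\frac{\sqrt{Z(s')}}{\ell'^2\sqrt{t-t'}}\,dt'\le\frac{C\sqrt{Z(s)}}\ell .$$
Here we used $\beta<1$. This proves (3.10).

For $|x|<\ell/2$ the same bound holds, except for the contribution of the inner part with $t-t'<\ell^2$. That contribution to $\tilde w$ has $L^1$-norm at most $C\ell^2\sqrt Z$. So in the variable $y$,
$$\inf_c\big\|w+4\log|y|-c\big\|_{L^1(B_K)}\le C_K\sqrt Z .$$
With (3.9) and interior estimates, this gives the convergence of $\nabla w$.

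The same splitting gives the same bounds for $V_n+4\log|y|$. Thus, at every scale $R\in[\ell,30\ell]$,
$$\omega\le C(Z+X^{1-\eta}),\qquad\inf_c\|\phi-c\|_{L^1(B_2)}\le C\sqrt Z .\tag{3.13}$$

**(Step 3)** Fix $s$. Work at scale $R=10\ell(s)$ during $[s-1,s+2]$, and put $\kappa=\delta_RX^{1/2-\eta}$. Along any sequence with $\kappa\to0$ and $s\to\infty$, dilating by $1+\delta_R$ about the centre of mass gives the limit $8\pi\delta_0$. By Lemma 3.1, $n$ is then $L^1$-close to a bubble. So Lemma 3.2 applies whenever $\kappa$ is below a small constant and $s$ is large.

In that case (3.3) gives $|F(n)-F_*|\le C\kappa^{1-\eta}$. Otherwise Lemma 3.11 gives $|F(n)-F_*|\le C\kappa\delta_R^{1/2}$. For $\nabla\phi$ we use the Gagliardo–Nirenberg inequality with (3.8) and (3.13). Altogether,
$$|\mathcal F-F_*|\le C\big(\kappa^{1-\eta}+\kappa\delta_R^{1/2}+Z^{1/3}\delta_R^{4/3}+Z+\omega\big).$$
All powers of $\delta_R$ here are at most $3/2$. Multiply $\mathfrak d\le-2\mathcal F'+C\omega$ by the fourth power of a time cut-off, integrate by parts, and use Young's inequality. The time integral of $\delta_R^2$ over $[s,s+1]$ is then at most $C(Z+X^{1-4\eta})$.

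**(Step 4)** Apply Lemma 2.3 at the same scale. Since $b\to0$, the mass in $r_\theta<|y|<2$ is at most $C_\theta X$ for large $s$. Hence
$$|b(s)-e^{-1/2}b(s+1)|\le C\theta\sqrt Z+C_\theta X^{1/2-2\eta}.$$
Summing over $s,s+1,\dots$ gives $|b|^2\le C\theta^2Z+C_\theta X^{1-4\eta}$. Take envelopes and choose $\theta$ small. Then $Z\le CX^{1-4\eta}$, and Step 3 gives (3.11). ∎

We have $\sqrt X+\ell+|b|\le C\delta$. Schauder estimates and (3.10) give $|u\nabla\xi|\le CX$ for $1\le|y|\le r_2/(2\ell)$. So by (2.3),
$$|b'|+|\mu'|\le C\delta,\qquad|E'|+|I'|+|(\mu^2)'|\le C\varepsilon,\qquad\text{where }\varepsilon:=\sqrt X\,\delta\ge X .\tag{3.14}$$

Call a time *regular* if $\delta X^{1/2-\eta}$ is small enough for Lemma 3.2 to apply at scale $\ell$, as in Step 3. Let $U^\sharp=U_{\mu^\sharp,b^\sharp}$ be the resulting bubble. Comparing first moments, we find
$$\|n-U^\sharp\|_1+\|n-U^\sharp\|_p+|\mu-\mu^\sharp|+|b-b^\sharp|\lessapprox\varepsilon .\tag{3.15}$$
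Put $U=U_{\mu,b}$. Then $\int|z||U-U^\sharp|\le C(|\mu-\mu^\sharp|+|b-b^\sharp|)$. This follows by differentiation if the parameters differ by less than $\mu/2$, and by bounding both moments otherwise. At times which are not regular, $1\lessapprox\varepsilon$. So at all large times,
$$\int_{\mathbb R^2}|z|\,|n-U|\lessapprox\varepsilon .\tag{3.16}$$

### 3.6. Moment identities

We write $\mathcal R$ for any quantity with $\mathcal R\lessapprox\delta\varepsilon$. By (3.11),
$$\int_s^{s+1}|\mathcal R|\lessapprox X^{3/2}.$$

Away from the core, $u$ is transported by the field $-4z/|z|^2$. For radial functions this gives the six-dimensional heat equation, familiar from the constructions of blow-up (see [BDPM]). We test against exact solutions of the adjoint problem. Put
$$\mathcal A\Psi=\zeta\Psi''+(\zeta-1)\Psi',\qquad\Theta=\frac{4\mu^2}{\mu^2+|z|^2},$$
where primes on $\Psi$ denote derivatives in $\zeta$.

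**Lemma 3.14.** *Let $\Psi(\zeta,s)$ satisfy $|\Psi'(0)|\le1$ and, for $j\le2$,*
$$\big|\nabla_z^j\big(\Psi-\Psi(0)-\Psi'(0)\zeta\big)\big|\le|z|^{4-j}\log\frac e{|z|}\quad(|z|\le1),\qquad|\nabla_z^j\Psi|\le e^{-|z|}\quad(|z|\ge1).$$
*Then*
$$\frac d{ds}\int\rho u\Psi=\int\rho u(\partial_s+\mathcal A)\Psi+\frac12\int U\Theta\Psi'+\Psi'(0)\Big[\Big(\frac d{ds}-1\Big)(\mathcal R-4\pi\tau\mu^2)+O(\ell\mu)\Big]+\mathcal R .$$

*Proof.* **(Step 1)** The left side equals
$$\int\rho u\Big[\partial_s\Psi+\Big(\frac y2-b'\Big)\cdot\nabla\Psi+\Delta\Psi+\nabla w\cdot\nabla\Psi\Big]+\int u\nabla\rho\cdot\nabla\Psi+\int(\rho-1)u\nabla\xi\cdot\nabla\Psi .$$
Since $|\nabla\rho|\le C\ell$, the last two terms are $\Psi'(0)O(\ell\mu)+\mathcal R$. Since $\int nz=O(X)$, we have $(\frac b2-b')\cdot\int\rho u\nabla\Psi=\mathcal R$. We use (3.10) for the density $(1-\chi^2)\rho u$. What remains is $\int\rho u(\partial_s+\mathcal A)\Psi+T_1+T_2$, where
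$$T_1=\int n\Big(\nabla V_n+\frac{4z}{|z|^2}\Big)\cdot\nabla\Psi,\qquad T_2=\int n\nabla\phi\cdot\nabla\Psi .$$

**(Step 2)** Let $m_0=\int n$ and $k_0=\Psi'(0)/2$, and put
$$k(z,z')=\frac{(\nabla\Psi(z)-\nabla\Psi(z'))\cdot(z-z')}{|z-z'|^2},\qquad\tilde k=k(z,z')-k(z,0)-k(0,z')+k_0 .$$
Symmetrization gives
$$T_1=-\frac1{4\pi}\iint nn\tilde k+\Big(4-\frac{m_0}{2\pi}\Big)\int n\,(k(z,0)-k_0)+\Big(16\pi-\frac{(m_0-8\pi)^2}{4\pi}\Big)k_0 .$$
The quadratic part of $\Psi$ drops out of $\tilde k$. Distinguishing whether or not $|z|$ and $|z'|$ are comparable, we get
$$|\tilde k|\le C|z||z'|\Big(1+\log_+\frac1{\max(|z|,|z'|)}\Big).$$
By (3.16), replacing $n$ by $U$ changes $T_1$ by $\lessapprox\sqrt X\varepsilon$. Hence $T_1=\frac12\int U\Theta\Psi'+\mathcal R$.

**(Step 3)** Let $\hat\Theta=\chi(2y)(\Theta-c)$, where $c\lessapprox X$ is chosen so that $\int\hat\Theta=0$. Let $D=\partial_s+\frac y2\cdot\nabla$, the rescaled time derivative at fixed $x$. We claim that
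$$T_2=\frac\tau2\Psi'(0)\int\hat\Theta\,Dw+\mathcal R .\tag{3.17}$$

Testing (3.2) with $\nabla\Psi$ gives $T_2=O(1+\varepsilon)$. Also $\|\hat\Theta\|_2\le C\mu$ and $\|Dw\|_{L^2(B_1)}\le C\delta$. So (3.17) is immediate at times which are not regular.

Consider a regular time. Testing (3.2) with constants gives $\int n\nabla\phi=O(\delta)$. By (3.15), we may therefore subtract from $\nabla\Psi$ its value at $y=b^\sharp$. The result is
$$\tfrac12\Psi'(0)(y-b^\sharp)+O\big(\sigma^2+\sigma|b-b^\sharp|\big),$$
with $\sigma$ as in Lemma 3.2. We have $\|\sigma^2n\|_p\lessapprox\varepsilon$ and $\|\sigma n\|_p\le C$. So by (3.8) and (3.15), we may drop the remainder and replace $n$ by $U^\sharp1_{B_2}$.

Now $U^\sharp(y-b^\sharp)=-\nabla\Theta^\sharp$, where $\Theta^\sharp$ is formed with $\mu^\sharp$ and $b^\sharp$. Since $\Delta\phi=g$ in $B_1$,
$$T_2=\tfrac12\Psi'(0)\int\chi(2y)\,\Theta^\sharp g+\mathcal R .$$
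The map $(\mu,b)\mapsto\Theta\in L^2$ is Lipschitz, and $\|g-\tau Dw\|_{L^2(B_1)}\lessapprox\varepsilon$ by Lemma 2.1. This proves (3.17).

**(Step 4)** Write $w=V_U+\hat w$, where $V_U=-2\log(\mu^2+|z|^2)$ and $\hat w=V_{n-U}+\phi$. We have
$$DV_U+2=-2\,\frac{(\mu^2)'-\mu^2+z\cdot(b-2b')}{\mu^2+|z|^2}=O\Big(\frac\delta{|z|}\Big).$$
Against this function we may replace $\hat\Theta$ by $\Theta$, and the odd term then integrates to zero. Thus
$$\int\hat\Theta\,DV_U=-8\pi\big((\mu^2)'-\mu^2\big)+\mathcal R .$$
For the rest we integrate by parts in time:
$$\int\hat\Theta\,D\hat w=\Big(\frac d{ds}-1\Big)\int\hat\Theta\hat w-\int\hat w\,D\hat\Theta .$$
Potentials of $L^2(B_1)$ functions are Hölder continuous with exponent $1-\eta$. By duality, (3.16) gives $\|V_{n-U}\|_{L^2(B_1)}\lessapprox\varepsilon$. Also $\operatorname{osc}_{B_1}\phi\le C\delta$. Both $\hat\Theta$ and $D\hat\Theta$ have mean zero, $L^2$-norm at most $C\delta$, and $L^1$-norm $\lessapprox\varepsilon$. So both integrals on the right are of type $\mathcal R$. ∎

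Direct integration gives
$$\tfrac12\int U\Theta=8\pi,\qquad\tfrac12\int U\Theta\zeta=2\pi\mu^2,\qquad\tfrac12\int U\Theta\zeta\log\zeta=2\pi\mu^2\Big(1+\log\frac{\mu^2}4\Big),$$
and $\int U\Theta\zeta^{3/2}=C\mu^3$. Let
$$\Psi_1(\zeta)=\int_0^\zeta xe^{-x}(\log x-1+\gamma)\,dx,$$
which vanishes at infinity. One checks that
$$\mathcal A\big[(1+\zeta)e^{-\zeta}\big]=0,\qquad\mathcal Ae^{-\zeta}=e^{-\zeta},\qquad\mathcal A\big[\zeta^2e^{-\zeta}\big]=-\zeta^2e^{-\zeta},\qquad\mathcal A\Psi_1=\zeta e^{-\zeta}.$$
Put $J=\int\rho u\,\zeta^2e^{-\zeta}$ and $\Phi_1=\int\rho u\Psi_1$. Apply Lemma 3.14 to these four functions, and integrate the second identity from $+\infty$. We obtain
$$E'=-2\pi\mu^2+\mathcal R,\tag{3.18}$$
$$E-I=4\pi\tau\mu^2-\int_s^\infty e^{s-s'}\big(2\pi\mu^2+O(\ell\mu)\big)\,ds'+\mathcal R,\tag{3.19}$$
$$J'=-J+4\pi\mu^2+\mathcal R,\tag{3.20}$$
$$I=2\pi\mu^2\Big(\log\frac4{\mu^2}-\gamma\Big)+\Phi_1'+\mathcal R .\tag{3.21}$$
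Moreover, by (3.16), for $X^{1/4}\le r\le1/2$,
$$\int_{|z|<r}\rho u\,\zeta-2\pi\mu^2\Big(\log\frac{r^2}{\mu^2}+O(1)\Big)\lessapprox r\varepsilon .\tag{3.22}$$

We pass from averaged to pointwise statements by the following consequence of (3.11) and (3.14).

**(P)** *Fix $\alpha\in(0,1/10]$. Within distance $X^\alpha$ of every large $s$ there is $s'$ with $\delta^2(s')\lessapprox X^{1-\alpha}$. The values of $E$, $I$ and $\mu^2$ at $s$ and $s'$ differ by $\lessapprox X^{1+\alpha/2}$.*

### 3.7. Proof of Theorem 1.2

As in the analysis of the semilinear heat equation by Filippas and Kohn [FK], either a neutral mode dominates or the decay is exponential. Here positivity rules out the second case.

**Lemma 3.15.** *As $s\to\infty$, $E\sim I\sim X/2$, and $E(s')/E(s)\to1$ uniformly for $|s'-s|\le1$.*

*Proof.* By (3.22) with $r=X^{1/4}$,
$$\mu^2|\log X|\le CI+CX^{0.74}\delta .\tag{3.23}$$
So (P) gives $\mu^2=o(X)$. Also $\ell^2=o(X)$, so (3.19) and (P) give $E-I=o(X)$. By (3.18), $h=|E|+I$ then varies by $o(X)$ on unit intervals.

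Suppose that the nondecreasing function $e^{\beta s}X$ is unbounded. Let $s'$ attain the supremum which defines $X(s)$. Then $s'\to\infty$ and $X(s')=h(s')$. For $s''$ between $s'$ and $s$, maximality gives $h(s'')\le\varpi(s''-s')h(s')$. The slow variation near $s'$ forces $s'-s\to0$. Hence $X\sim h$, and the lemma follows.

It remains to exclude $X\le Ce^{-\beta s}$. In that case put $\langle v\rangle=\int_s^\infty e^{(s'-s)/2}|v|\,ds'$. By (3.23), (3.18) and (3.19),
$$s\langle\mu^2\rangle\le C\langle I\rangle+Ce^{-1.2s},\qquad\langle I\rangle\le C\langle\mu^2\rangle+Ce^{-s/2}\langle\mu^2\rangle^{1/2}+Ce^{-1.4s}.$$
So $\langle I\rangle\le Ce^{-s}/s$, and (3.12) gives $P\le Cse^{-s}$. Splitting at $\zeta=C\log s$ gives $J\le CI\log s+s^{-2}P$. Therefore
$$\int_s^{s+1}J=o(e^{-s}).\tag{3.24}$$

For a lower bound, let $\Psi_0=\zeta^2e^{-\zeta}-\theta\zeta(1+\zeta)^{-3}$. The function $(\mathcal A+1.3)[\zeta(1+\zeta)^{-3}]$ is negative near $0$ and near $\infty$. Hence $(\mathcal A+1.3)\Psi_0>0$ on $(0,\infty)$ for small $\theta>0$.

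The function $\psi=\Psi_0(|y|^2/4)_+$ has compact support away from $0$. On that support, $\rho\to1$ and $\nabla w\to-4y/|y|^2$ uniformly. Kato's inequality gives $\frac d{ds}\int\rho u\psi\ge-1.3\int\rho u\psi$ for large $s$. Thus $J\ge ce^{-1.3s}$. By (3.20), for all $s'>s$,
$$e^{s'}J(s')\ge e^sJ(s)-Ce^{-0.4s}\ge ce^{-0.3s}-Ce^{-0.4s}.$$
The right side is positive for large fixed $s$, which contradicts (3.24). ∎

*Proof of Theorem 1.2.* The point is simple by Proposition 3.10. Let $c_\tau=\log4-\gamma-1+2\tau$, and define $L(s)\to\infty$ by
$$E=2\pi e^{-L}(L+c_\tau).$$
By Lemma 3.15, $L\sim|\log X|$, and $L$ varies by $o(1)$ on unit intervals.

**(Step 1)** We show that $\mu^2\sim e^{-L}$. Use (3.22) with $r=X^\alpha$ at the time given by (P). Since $I\sim E$, this gives $\mu^2\le(1+C\alpha)e^{-L}$ for large $s$. Then (3.20) gives $J\le Ce^{-L}$.

Fix $s_1$ and $r\in[X^{1/10},1]$. On $[s_1-1,s_1]$ put
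$$\Psi=e^{s-s_1}q^{-3}\zeta^2e^{-\zeta/q},\qquad q=1-(1-r^2)e^{s-s_1}\ge c(r^2+s_1-s).$$
Then $(\partial_s+\mathcal A)\Psi=0$ and $\Psi'(0)=0$, and Lemma 3.14 applies to $cr^6\Psi$. So at time $s_1$,
$$\int\rho u\Psi\le CJ(s_1-1)+Cr^{-4}e^{-L}+Cr^{-6}X^{1.4}.$$
Consequently
$$\int_{r/2<|z|<r}\rho u\,\zeta\le Ce^{-L}\qquad\text{for }X^{1/10}\le r\le1 .\tag{3.25}$$
The region $|z|>X^\alpha$ thus contributes at most $C\alpha Le^{-L}$ to $I$. Now (3.22) and (P) give $\mu^2\ge(1-C\alpha)e^{-L}$. Since $\alpha$ is arbitrary, $\mu^2=(1+\vartheta)e^{-L}$ with $\vartheta\to0$.

**(Step 2)** We determine $L$ up to $o(1)$. By (3.18),
$$(L+c_\tau-1)L'=1+\vartheta+e^L\mathcal R .\tag{3.26}$$
Hence $L\sim\sqrt{2s}$, and every positive power of $X$ is integrable.

We have $|\Psi_1|\le C\zeta^{3/2}$ near $0$ and $|\Psi_1|\le C\zeta^2e^{-\zeta}$ elsewhere. So $\Phi_1=O(e^{-L})$ by (3.25). The function $\Phi_2=\int_s^\infty e^{s-s'}\mu^2\,ds'$ is also $O(e^{-L})$, and $\Phi_2=\mu^2+\Phi_2'$. Put $\Phi=\Phi_1-2\pi\Phi_2$. Then (3.19) and (3.21) give, for some $c>0$,
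$$E=2\pi\mu^2\Big(\log\frac1{\mu^2}+c_\tau\Big)+\Phi'+\mathcal R+O(X^{1+c}).$$
Dividing by $E$, we find
$$\vartheta=o(1/L)-\Phi'/E+\text{(integrable terms)}.$$
Integration by parts and (3.18) give
$$\int^s\frac{\Phi'}E=O\Big(1+\int^sL^{-2}\Big)=O(\log s).$$
So $\int^s\vartheta=o(\sqrt s)$, and (3.26) yields $L+c_\tau-1=\sqrt{2s}+o(1)$. Therefore
$$\mu^2\sim4e^{2\tau-2-\gamma}e^{-\sqrt{2s}},\qquad\text{that is,}\qquad\ell\mu\sim\lambda(t).$$

**(Step 3)** Put $x(t)=\ell b=o(\ell)$. At a boundary point, $x(t)$ lies on the boundary by reflection symmetry. At the time $s'$ given by (P) with $\alpha=1/10$, (3.16) gives $\int|z||n-U|=o(\mu)$. The integral of $\delta$ over $|s''-s|\le X^{1/10}$ is also $o(\mu)$.

Rescale about $(x(t),t)$ by $\lambda(t)$. By (2.3), $\rho u$ converges weakly to $U_{1,0}$, uniformly on bounded time intervals. By Lemma 2.2 and the Hölder estimate, the convergence is locally uniform.

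This bubble accounts for the whole weight in (3.5), which gives the $L^1$ statement. For large $K$, the remaining mass near $a$ is less than $\varepsilon_0$ outside $B_{K\lambda/2}(x(t))$. Lemma 2.2 then gives $\lambda^2u\le C/K^2$ outside $B_{K\lambda}(x(t))$, and the $L^\infty$ statement follows. The chart is $C^1$ and isometric at $a$, so (1.2) holds in the original coordinates. ∎

*Proof of Corollary 1.4.* Since $f>0$, we have $\sum_am(a)<\|u_0\|_{L^1}$. Apply Proposition 3.10 and Theorem 1.2. ∎

### 3.8. Proof of Theorem 1.3

Statements 2 and 3 are equivalent by Theorem 1.2.

Suppose that all blow-up points are simple, and fix one of them. Consider an annulus $|y|\sim r$ with $1\le r\le r_2/(4\ell)$. Schauder estimates for $u$ and $w+4\log|y|$, together with (3.9) and (3.10), give
$$r^2|\nabla^2u|\le CX,\qquad r|Dw|\le C\sqrt Z .$$
Since $u\ge0$, the first bound implies $|\nabla u|^2/u\le CX/r^2$. So each of the $O(s)$ dyadic annuli contributes at most $CZ$ to $\ell^2\mathcal D$. The disc $B_1$ contributes at most $\delta^2$. By (3.11) and $X\le Ce^{-\sqrt s}$, the function $sZ+\delta^2$ is integrable. Away from the blow-up points the dissipation is bounded, by the same estimates. Hence $\int_0^T\mathcal D<\infty$, which is statement 1.

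Conversely, let $\int_0^T\mathcal D<\infty$. Suppose that some point has weight $m>8\pi$ in its chart. At scales $R\to0$, the total dissipation on $[-4,0)$ tends to $0$. By (2.3), $\rho u\rightharpoonup m\delta_0$ uniformly on this interval.

By Lemma 2.2, (3.7) holds on $[-1,0)$, and $u\to0$ uniformly on $A$. Any limit of $\nabla w+\frac m{2\pi}\frac y{|y|^2}$ is harmonic in the plane, so it vanishes by Lemma 2.1. Hence $\omega\to0$. By Lemma 3.11, the oscillation of $\mathcal F=\mathcal F_R$ on $[-1,-1/4]$ tends to $0$.

Time $-1/4$ at scale $R$ is time $-1$ at scale $R/2$. The change of cut-off costs $o(1)$, since $u$ and $\nabla\phi$ tend to $0$ on $A$ and $\nabla\phi$ is bounded in $L^1(B_2)$. So (2.1) gives
$$\mathcal F_{R/2}(-1)=\mathcal F_R(-1)+\Big(\frac{m^2}{4\pi}-2m\Big)\log2+o(1).$$
Thus $\mathcal F_{2^{-k}}\to+\infty$ uniformly on $[-1,-1/4]$.

Choose times in this interval at which the rescaled dissipation is at most $1$. There $\int\chi^2|\nabla\phi|^2\le C$ by (3.8), so $F(n)\to+\infty$. This contradicts Lemma 3.3(b). Hence every blow-up point is simple. ∎
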